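\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{CorThm}[Thm]{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Known}[Prop]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\h}{h}
\DeclareMathOperator{\m}{m}
\newcommand{\tl}{\operatorname{t}_\lambda}

\begin{document}
\title[Zero estimates without the D-property]{Zero estimates for trajectories of polynomial vector fields without the D-property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Binyamini and Salant bounded the order, and hence the number of zeroes, of an integer polynomial of degree $d$ and logarithmic height $h$ on a compact piece of a trajectory in $\C^n$ by $C(d+h)^n$. They assume that the vector field is defined over a number field and has the global D-property.

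We bound the number of zeroes by $Cd^{2n-1}$ for every complex vector field, trajectory and polynomial. This follows from a B\'ezout theorem, with the optimal exponent, for real Noetherian functions of any number of variables. We also strengthen the order bound. It becomes $Cd^{n-1}(d+h)$ under the original hypotheses. For trajectories through a nonsingular algebraic point it becomes $Cd^n\log d$ for all complex polynomials, which is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $\xi$ be a polynomial vector field on $\C^n$, and write $D_r=\{|z|<r\}$. By a \emph{trajectory} we mean a nonconstant map $\gamma$ to $\C^n$, holomorphic near $\overline{D_1}$, such that $\xi(\gamma(z))=a(z)\gamma'(z)$ for some meromorphic $a\not\equiv0$. It may pass through singular points of $\xi$. Let $\kappa$ be the dimension of the Zariski closure of its image, and call $\gamma$ \emph{dense} if $\kappa=n$.

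\begin{Def}
The field $\xi$ has the \emph{global D-property} if some nonzero polynomial belongs to every nonzero $\xi$-invariant prime ideal of $\C[x_1,\dots,x_n]$.
\end{Def}

\begin{Def}[order]
For a nonzero polynomial $p$, let $|p|$ be the largest modulus of a coefficient, and put
\[
\ord_\gamma p:=\log|p|-\log\max_{\overline{D_1}}|p\circ\gamma| .
\]
\end{Def}

If $p$ has coefficients in a number field, $\h(p)$ denotes its logarithmic height. Our starting point is the following global counterpart of Nesterenko's multiplicity estimate \cite{N}.

\begin{Known}[Binyamini--Salant \cite{BS}]\label{thm:BS}
Let $\xi$ be defined over a number field $K$ and have the global D-property, and let $\gamma$ be dense. For nonzero $p\in K[x_1,\dots,x_n]$, both $\ord_\gamma p$ and the number of zeroes of $p\circ\gamma$ in $\overline{D_1}$ are at most $C(\deg p+\h(p))^n$.
\end{Known}

Our main theorem is a polynomial zero estimate that needs none of these hypotheses and does not involve the height.

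\begin{Thm}[see \S\ref{sec:zeros}]\label{thm:A}
For every $\xi$ and $\gamma$ there is a constant $C$ with the following property. Let $d\ge1$, let $p\in\C[x_1,\dots,x_n]$ have degree at most $d$, and suppose that $f:=p\circ\gamma\not\equiv0$. Then the number of zeroes of $f$ in $\overline{D_1}$, counted with multiplicities, and the two quantities
\[
\log\frac{\max_{\overline{D_1}}|f|}{\max_{\overline{D_{1/e}}}|f|},
\qquad
\int_{D_1}\Big|\frac{f'}{f}\Big|\,dA
\]
are all at most $Cd^{2\kappa-1}$.
\end{Thm}

We deduce it from a B\'ezout theorem for leaves of any dimension. In the statement, $f=(f_1,\dots,f_r)$, and a \emph{regular solution} is a point $t$ such that $f(\Gamma(t))=0$, the differentials $df_j$ are independent at $\Gamma(t)$, and $d(f\circ\Gamma)_t$ is injective. For $r=m$ these are the usual nondegenerate solutions.

\begin{Thm}[see \S\ref{sec:zeros}]\label{thm:B}
Let $1\le m\le r\le n$ and $\delta\ge1$. Let $\xi_1,\dots,\xi_m$ be polynomial vector fields on $\R^n$ and $f_1,\dots,f_r$ real polynomials, all of degree at most $\delta$. Suppose that each $\xi_i$ is $\Lambda$-Lipschitz on an open ball $U$, and that $\Gamma:[0,1]^m\to U$ satisfies $\partial\Gamma/\partial t_i=\xi_i(\Gamma)$ for all $i$. Then the number of regular solutions in $(0,1)^m$ is at most
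\[
C_n(1+\Lambda)^m\,\deg f_1\cdots\deg f_r\cdot\delta^{\,n-r},\qquad C_n=(2n)^{O(n^2)}.
\]
\end{Thm}

\begin{CorThm}\label{cor}
Let all degrees be at most $\delta$, and let $\Lambda$ be a Lipschitz constant for the vector fields on an open ball containing the solution.
\begin{enumerate}
\item On a real solution $[0,T]\to\R^n$ of $\dot x=\xi(x)$, a real polynomial either vanishes identically or has at most $C_n(1+\Lambda T)\delta^n$ distinct zeroes.
\item Let $\Gamma$ be a holomorphic map to $\C^n$, defined near the closed unit cube of $\C^m=\R^{2m}$, with $\partial\Gamma/\partial t_i=\xi_i(\Gamma)$. A system $p_1\circ\Gamma=\dots=p_m\circ\Gamma=0$ has at most $C_{2n}(1+\Lambda)^{2m}\delta^{2n}$ isolated solutions in the open cube, counted with multiplicities.
\end{enumerate}
\end{CorThm}

The order cannot be bounded in the generality of Theorem~\ref{thm:A} (see \S\ref{sec:examples}), so here we keep the arithmetic setting. The next theorem contains Theorem~\ref{thm:BS} and makes the dependence on the height linear.

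\begin{Thm}[see \S\ref{sec:order}]\label{thm:C}
Under the hypotheses of Theorem~\ref{thm:BS}, there is a constant $C$ such that every nonzero $p\in K[x_1,\dots,x_n]$ of degree $d\ge1$ satisfies
\[
\ord_\gamma p\le Cd^{\,n-1}(d+\h(p)).
\]
\end{Thm}

For most trajectories the height and the D-property can both be removed.

\begin{Thm}[see \S\ref{sec:noheight}]\label{thm:D}
Let $\xi\ne0$ be defined over a number field. There is a set $\mathcal N\subset\C^n$ of Lebesgue measure zero with the following property. Let $\gamma$ be a dense trajectory such that $\gamma(D_1)$ contains either an algebraic point where $\xi\neq0$, or a point outside $\mathcal N$. Then there is a constant $C$ such that every nonzero $p\in\C[x_1,\dots,x_n]$ of degree at most $d$, where $d\ge2$, satisfies
\[
\ord_\gamma p\le Cd^{\,n}\log d .
\]
\end{Thm}

As in \cite{BS}, Jensen's formula and Cartan's lemma turn a bound $\ord_\gamma p\le S$, with $S\ge d$, into two further statements. There are $O(S)$ zeroes in $\overline{D_1}$. For $0<\varepsilon<1/e$, we have $\log|p\circ\gamma|\ge\log|p|-O(S\log\frac1\varepsilon)$ on $\overline{D_{1/e}}$ outside discs of total diameter less than $\varepsilon$.

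\subsection*{Sharpness}
The exponents of $\delta$ and $\Lambda$ in Theorem~\ref{thm:B} are optimal for $r=m$, and the rate $d^n\log d$ in Theorem~\ref{thm:D} is optimal for $n\ge2$ (see \S\ref{sec:examples}). In Theorem~\ref{thm:A} we expect the true exponent to be $\kappa$, and \emph{we have not proved this}. Corollary~\ref{cor}(1) gives the exponent $n$ for real zeroes. Theorem~\ref{thm:D} gives it for complex zeroes, up to a logarithm, under its hypotheses.

\subsection*{Earlier work}
For arbitrary vector fields, Novikov and Yakovenko \cite{NY} gave an explicit zero estimate which is not polynomial in $d$. To our knowledge, the earlier polynomial bounds for nonlinear systems all require additional hypotheses. Binyamini \cite{B1} obtained $Cd^{2\kappa(n+1)}\log d$ for fields over $\overline{\mathbb Q}$ with constructible orbits. Comte and Yomdin \cite{CY2} treated rational equations with rational initial conditions; see also Gasbarri \cite{G}. The rate in Theorem~\ref{thm:D} was found for the curve $(z,e^z)$ by Coman and Poletsky \cite{CP}.

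In several variables, Khovanskii's theorem \cite{Kh} covers real Pfaffian systems, and he conjectured an effective bound for Noetherian systems. Binyamini \cite{B3} proved this with a primitive recursive bound. The polynomial bounds of \cite{B2} depend on heights and on the distance to the locus of improper intersection. A bound polynomial in the degree is predicted by the conjecture of Binyamini and Novikov \cite{BN} that restricted Noetherian functions generate a sharply o-minimal structure. Corollary~\ref{cor}(2) supplies such a bound. We do not prove sharp o-minimality itself.

Our main tool extends the absolute rotation of Comte and Yomdin \cite{CY1}, who bounded the rotation of a Lipschitz trajectory around a point and around another trajectory. It is also related to the Rolle theorem of Khovanskii and Yakovenko \cite{KY}. The proof of Theorem~\ref{thm:C} follows the scheme of \cite{N,BS}, with a weight on the height.

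\section{Preliminaries}

\subsection{Constants and multivectors}
Outside \S\ref{sec:rot}, the letters $C$ and $c$ denote positive constants that depend only on $n,\xi,\gamma,K$ and may change from line to line.

Exterior powers of Euclidean space carry the induced inner product. For a unit vector $u$, let $P$ be the map on multivectors induced by the orthogonal projection onto $u^\perp$. Then $P$ is an orthogonal projection and $|PA|=|u\wedge A|$.

\subsection{Results from intersection theory}\label{sec:elim}
This material is needed only in \S\S\ref{sec:order}--\ref{sec:noheight}. We follow \cite[Ch.~3, \S4]{NP}; see also \cite{BS}. We have $\h(F)=\sum_v\log|F|_v\ge0$. Here the absolute values of $K$ satisfy the product formula, and one of them is the usual one. For a form $F$ and points $\omega,b\in\C^{n+1}\setminus0$, with the maximum norm, put
\[
\|F\|_\omega=\frac{|F(\omega)|}{|F|\,|\omega|^{\deg F}},\qquad
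\|\omega-b\|=\frac{\max_{i,j}|\omega_ib_j-\omega_jb_i|}{|\omega|\,|b|}.
\]
A homogeneous unmixed ideal $I\subset K[x_0,\dots,x_n]$ has a degree $\deg I$, a height $\h(I)$ and a value $|I(\omega)|$, defined through its Chow form. Let $\rho_I(\omega)$ be the least value of $\|\omega-b\|$ over the zeroes $b$ of $I$. We identify affine polynomials and primes with their homogenizations. Gelfond's inequality says that $\log|F_1\cdots F_k|$ and $\sum\log|F_i|$ differ by at most $C\sum\deg F_i$.

For $\lambda\ge1$, define the \emph{weighted size} of a polynomial or an ideal by
\[
\tl:=\deg+\h/\lambda .
\]
No constant will depend on $\lambda$. In this notation, \cite[Ch.~3, Propositions 4.7, 4.8, 4.11, 4.13]{NP} give the following four facts.
\begin{itemize}
\item[(E1)] If $I$ has associated primes $\fp_j$ with exponents $k_j$, then $\sum k_j\tl(\fp_j)\le C\tl(I)$ and $\sum k_j\log|\fp_j(\omega)|\le\log|I(\omega)|+C\deg I$.
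\item[(E2)] If $I=(F)$, then $\tl(I)\le C\tl(F)$ and $\log|I(\omega)|\le\log\|F\|_\omega+C\deg F$.
\item[(E3)] Let $\fp$ be a prime of positive dimension and $G\notin\fp$ a nonconstant form. There is an unmixed ideal $J$ with $\dim J=\dim\fp-1$ and $\tl(J)\le C\tl(\fp)\tl(G)$ such that, whenever $\|G\|_\omega\le\rho_\fp(\omega)$,
\[
\log|J(\omega)|\le\log|\fp(\omega)|+C\lambda\tl(\fp)\tl(G).
\]
\item[(E4)] $-\log|I(\omega)|\le C\deg I\cdot\log^+(1/\rho_I(\omega))+C\lambda\tl(I)$.
\end{itemize}
We also use two elementary estimates, proved in the appendix of \cite{BS}.
\begin{itemize}
\item[(E5)] If the form $F$ vanishes at $b$, then $\|F\|_\omega\le e^{C\deg F}\|\omega-b\|$.
\item[(E6)] If $\fp$ is a prime of dimension zero with zeroes $b_1,\dots,b_{\deg\fp}$, then $|\fp(\omega)|\ge e^{-C\deg\fp}\prod_i\|\omega-b_i\|$.
\end{itemize}
Finally, extend $\deg$ and $\h$ additively to effective cycles. The arithmetic B\'ezout inequality \cite{BGS} for a proper intersection reads
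\[
\h(Z\cdot\operatorname{div}F)\le\h(Z)\deg F+\deg Z\,\h(F)+C\deg Z\deg F .
\]
Apply it repeatedly, keeping only the components that contain the variety of a given prime $\fq\subset R:=K[x_1,\dots,x_n]$. Since $R_\fq$ is Cohen--Macaulay, we obtain:
\begin{itemize}
\item[(E7)] If $F_1,\dots,F_r\in R$ form a system of parameters in $R_\fq$, generating an ideal of colength $\ell$, then $\ell\,\tl(\fq)\le C\prod_i\tl(F_i)$.
\end{itemize}

\section{Sketch of the proof of the main theorem}

Let $V$ be the zero set of $f_1,\dots,f_r$. We estimate the volume swept out on the sphere by the direction of $\Gamma(t)-x$, as $t$ ranges over the cube and $x$ over $V$. This is a Gauss linking integral taken without signs. If we first lift $\Gamma$ slightly into an extra dimension, each regular solution contributes a hemisphere. The estimate is proved by induction on $\dim\Gamma+\dim V$.
\begin{enumerate}
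\item We replace $\xi_i(\Gamma(t))$ by $\xi_i(x)$ in the integrand. By the Lipschitz condition, the error is an integral of the same kind for slices of $\Gamma$.
\item The new integrand involves the plane spanned by $T_xV$ and the $\xi_i(x)$, which depends algebraically on $x$. If this plane were constant, the integrand would be dominated by the differential of a bounded form.
\item Stokes' formula leaves boundary terms and terms that measure the variation of the plane. By the coarea formula these are integrals of the same kind, for faces of the cube and for hypersurface sections of $V$ of degree $O(\delta)$.
\end{enumerate}
The argument never needs a lower bound for the angle between $\Gamma$ and $V$. This is why heights and invariant varieties play no role.

\section{The rotation of a leaf around a variety}\label{sec:rot}

\subsection{Statement}
Fix a ball $U=\{|x|<\varrho\}\subset\R^n$ and a number $\varepsilon>0$. An \emph{$m$-leaf of degree $\delta$} is a map $\Gamma:B=[0,1]^m\to U$ with $\partial\Gamma/\partial t_i=\xi_i(\Gamma)$, where the $\xi_i$ have degree at most $\delta$ and are $1$-Lipschitz on $U$. Freezing some of the $t_i$ gives a leaf again. A \emph{variety of type $(k,\delta,\Delta)$} is a $k$-dimensional manifold
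\[
V=\{x\in U:\ f_1=\dots=f_{n-k}=0,\ df_1\wedge\dots\wedge df_{n-k}\ne0\},
\]
where $\deg f_j\le\delta$ and $\prod\deg f_j\le\Delta$. On $B\times V$ define
\[
y(t,x)=(\Gamma(t)-x,\varepsilon)\in\R^{n+1},\qquad u=y/|y| .
\]
Thus $u$ takes values in the open upper hemisphere $S^n_+$. Let $l=m+k$, and let $\Rot(\Gamma,V)$ be the integral over $B\times V$ of the $l$-dimensional Jacobian of $u$. For $l=0$ it is the number of points of $V$.

\begin{Prop}\label{prop:rot}
If $l\le n$, then $\Rot(\Gamma,V)\le c_l\Delta\delta^k$, where $c_l=(2n)^{O(nl)}$ is nondecreasing in $l$ and does not depend on $\varepsilon$ or $\varrho$.
\end{Prop}

For $l=0$ this is B\'ezout's theorem, with $c_0=1$. Assume that $l\ge1$ and that the proposition holds for smaller $l$. Call a quantity \emph{admissible} if its absolute value is at most $(2n)^{O(n)}c_{l-1}\Delta\delta^k$. We must show that $\Rot(\Gamma,V)$ is admissible.

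\subsection{Main ingredient}
Let $\sigma=\sum_I\sigma_Ie_I\in\Lambda^l\R^n$ be nonzero. Regard $\sigma^*=\sum\sigma_I\,du_I$ as a constant $l$-form on $\R^{n+1}$, and let $\alpha$ be its contraction with the radial vector field. For $u\in S^n_+$ put
\[
s=|u\wedge\sigma|,\qquad \eta=(2-s)\,\alpha=\sum_{|J|=l-1}\eta_J(u,\sigma)\,du_J .
\]
Since $u_{n+1}>0$ we have $s>0$, so the $\eta_J$ are smooth. Also $s$ is $1$-Lipschitz in $\sigma$. Hence, for $|\sigma|=1$,
\begin{equation}\label{eq:bounded}
|\eta_J|\le2n,\qquad |\partial\eta_J/\partial\sigma_I|\le n+2 .
\end{equation}

\begin{Lem}\label{lem:form}
For a fixed simple unit $l$-vector $\sigma$, we have $d\eta=\psi\,\sigma^*$ on $S^n_+$, where $1\le s\psi\le l+1$.
\end{Lem}

\begin{proof}
After a rotation of $\R^n$ we may take $\sigma=e_1\wedge\dots\wedge e_l$. On the sphere $s^2=1-\sum_{i\le l}u_i^2$, so $-s\,ds\wedge\alpha=(1-s^2)\sigma^*$. Also $d\alpha=l\sigma^*$. Therefore $s\psi=1-s^2+ls(2-s)$. For $0<s\le1$ this lies between $1+2s(1-s)$ and $l+1$.
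\end{proof}

\subsection{The induction step}

\subsubsection*{Moving the vector fields to $V$}
Let $T$ be the polynomial $k$-vector Hodge dual to $df_1\wedge\dots\wedge df_{n-k}$. Then $\tau=T/|T|$ is a unit tangent $k$-vector of $V$. Orient $B\times V$ by the unit $l$-vector $\mathbf e=(-1)^k\partial_{t_1}\wedge\dots\wedge\partial_{t_m}\wedge\tau$. Put
\[
A=\xi_1(\Gamma)\wedge\dots\wedge\xi_m(\Gamma)\wedge\tau,\qquad
A_0=\xi_1(x)\wedge\dots\wedge\xi_m(x)\wedge\tau .
\]
Since $du=|y|^{-1}P\,dy$, we have $u_*\mathbf e=|y|^{-l}PA$. The Jacobian of $u$ is therefore $j=|y|^{-l}|PA|$.

For a proper subset $H$ of $\{1,\dots,m\}$, let
\[
j_H=|y|^{-|H|-k}\,\Big|u\wedge\bigwedge_{i\in H}\xi_i(\Gamma)\wedge\tau\Big|,
\qquad \mathcal E=\sum_H j_H .
\]
Here $j_H$ is the Jacobian of $u$ when the $t_i$ with $i\notin H$ are frozen. By Fubini's theorem and the induction hypothesis, $\int_{B\times V}\mathcal E$ is admissible. Write $\xi_i(x)=\xi_i(\Gamma)+w_i$. The Lipschitz condition gives $|w_i|\le|y|$, and expanding the wedge product $A_0$ gives
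\begin{equation}\label{eq:error}
|y|^{-l}\,|P(A-A_0)|\le\mathcal E .
\end{equation}

\subsubsection*{A pointwise inequality}
The polynomial $l$-vector $S=\xi_1\wedge\dots\wedge\xi_m\wedge T$ has degree at most $2n\delta$. At points of $V$ where $S=0$ we have $A_0=0$, so $j\le\mathcal E$ by \eqref{eq:error}.

On $V^\circ=V\cap\{S\ne0\}$ put $\sigma(x)=S/|S|$, so that $A_0=|A_0|\sigma$. Substituting $u(t,x)$ and $\sigma(x)$, we regard $\eta$ and $\Omega:=\psi\sum\sigma_I\,du_I$ as forms on $B\times V^\circ$. Using $|P\sigma|=s$ and Lemma~\ref{lem:form}, we get
\begin{align*}
|y|^l\,\Omega(\mathbf e)=\psi\,\langle P\sigma,PA\rangle
&=\psi s^2|A_0|+\psi\,\langle P\sigma,P(A-A_0)\rangle\\
&\ge|PA_0|-(l+1)|P(A-A_0)| .
\end{align*}
Together with \eqref{eq:error}, this yields
\begin{equation}\label{eq:pointwise}
j\le\Omega(\mathbf e)+(l+2)\mathcal E\qquad\text{on }B\times V^\circ .
\end{equation}

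\subsubsection*{Stokes' formula}
Let $g=|S|^2(\varrho^2-|x|^2)$, a polynomial of degree at most $6n\delta$. Fix a smooth nondecreasing function $\beta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\theta>0$ put $\chi=\beta(g/\theta)$.

If $g(x)>0$, then $x\in U$ and $T(x)\ne0$. So $\{f_1=\dots=f_{n-k}=0,\ g\ge\theta\}$ is a compact subset of $V^\circ$, and $\chi$ has compact support in $V^\circ$. As $\theta$ decreases to $0$, $\chi$ increases to $1$ on $V^\circ$. By \eqref{eq:pointwise} and monotone convergence, it suffices to show that $\int\chi\Omega$ is admissible, uniformly in $\theta$.

By Lemma~\ref{lem:form} and Stokes' formula,
\begin{equation}\label{eq:stokes}
\int\chi\Omega=\int_{\partial B\times V^\circ}\chi\eta-\int d\chi\wedge\eta
-\sum_{I,J}\int\chi\,\frac{\partial\eta_J}{\partial\sigma_I}\,d\sigma_I\wedge du_J .
\end{equation}
On a manifold of dimension $l-1$, the density $|du_J|$ is at most the Jacobian of $u$. So the first term is admissible, by \eqref{eq:bounded} and the induction hypothesis for the $2m$ faces of $B$.

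\subsubsection*{Slicing $V$}
The other two terms vanish if $k=0$, so let $k\ge1$. Let $\phi$ be $g$ or one of the $\sigma_I$, and put $V_b=\{x\in V^\circ:\phi=b,\ d(\phi|_V)\ne0\}$. For $b\ne0$, the set $V_b$ is an open subset of a variety of type $(k-1,\,6n\delta,\,6n\delta\Delta)$. If $\phi=g$, we add the equation $g-b=0$. If $\phi=\sigma_I$, we add $S_I^2-b^2|S|^2=0$, whose differential at the points of $V_b$ is $2b|S|^2d\sigma_I$. The induction hypothesis gives
\[
\int_{B\times V_b}|du_J|\le(6n)^kc_{l-1}\Delta\delta^k .
\]
By the coarea formula,
\begin{align*}
\int|d\chi\wedge du_J|&=\int_0^\infty\frac{\beta'(b/\theta)}{\theta}\int_{B\times V_b}|du_J|\;db &&(\phi=g),\\
\int|d\sigma_I\wedge du_J|&=\int_{-1}^1\int_{B\times V_b}|du_J|\;db &&(\phi=\sigma_I).
\end{align*}
The weights in $b$ have total mass $1$ and $2$, so both integrals are admissible. There are at most $4^n$ pairs $(I,J)$. By \eqref{eq:bounded}, all of \eqref{eq:stokes} is admissible. This proves Proposition~\ref{prop:rot}.\qed

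\section{Proof of the zero estimates}\label{sec:zeros}

\subsection{Proof of Theorem~\ref{thm:B}}
Translate the centre of $U$ to the origin. Let $V$ be the variety defined by $f_1,\dots,f_r$, so that $k=n-r$ and $l=m+k\le n$. Divide $B$ into $L^m$ equal cubes, where $L=\lfloor\Lambda\rfloor+1$. After rescaling, each gives a leaf for the $1$-Lipschitz fields $\xi_i/L$. The integral $\Rot$ is additive and does not depend on the parametrization. Hence for every $\varepsilon>0$,
\[
\Rot(\Gamma,V)\le c_n(1+\Lambda)^m\deg f_1\cdots\deg f_r\cdot\delta^{\,n-r}.
\]

Let $t_0\in(0,1)^m$ be a regular solution. The map $(t,x)\mapsto\Gamma(t)-x$ on $B\times V$ vanishes at $(t_0,\Gamma(t_0))$, and its differential $\Phi$ there is injective. Take local coordinates centred at this point and rescale them by $\varepsilon$. As $\varepsilon\to0$, the map $u$ converges in $C^1$ on compact sets to
\[
v\mapsto(\Phi v,1)/|(\Phi v,1)|,\qquad v\in\R^l,
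\]
which parametrizes an open $l$-dimensional hemisphere. So any fixed neighbourhood of the point contributes at least $\frac12\operatorname{vol}(S^l)-o(1)$ to $\Rot(\Gamma,V)$. Apply this to any finite set of regular solutions, with disjoint neighbourhoods. Since $\operatorname{vol}(S^l)\ge(2n)^{-O(n)}$, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor}}
(1) Suppose that $p$ has $Z$ distinct zeroes on the solution and does not vanish identically. For small generic $b>0$, one of $p\pm b$ has at least $Z-1$ simple zeroes in $(0,T)$. Apply Theorem~\ref{thm:B} to the field $T\xi$, and enlarge $C_n$ slightly.

(2) Take finitely many isolated solutions, of total multiplicity $\mu$. For a small regular value $b$, the system $p\circ\Gamma=b$ has at least $\mu$ nondegenerate solutions near them. Apply Theorem~\ref{thm:B} in $\R^{2n}$, to the $2m$ fields $\xi_j,\ i\xi_j$ and to the real and imaginary parts of the equations.\qed

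\subsection{Proof of Theorem~\ref{thm:A}}
The Zariski closure $X$ of the image of $\gamma$ is irreducible, and $\gamma$ meets its smooth locus. So there are polynomials $g_1,\dots,g_{n-\kappa}$ vanishing on $X$ whose differentials are independent at $\gamma(z)$ for all $z$ outside a discrete set. We may assume that the first coordinate $\gamma_1$ is not constant.

Fix a circle $|z|=r>1$, bounding a closed disc on which $\gamma$ is holomorphic, along which $a\ne0,\infty$, $\gamma_1'\ne0$, and the $dg_j$ are independent. Near each point of this circle we have two holomorphic coordinates. One is the time $t=\int dz/a$, for which $d\gamma/dt=\xi(\gamma)$. The other is $w=\gamma_1(z)$. Choose a small square in the coordinate $t$, and inside it a smaller square $Q=[w_1,w_1+\ell]\times[w_2,w_2+\ell]$ in the coordinate $w$, both centred at the point.

For $0\le b<\ell/d$ and $0\le\theta<\pi$, consider in $\R^{2n}$ the system
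\begin{gather*}
\operatorname{Re}g_j=\operatorname{Im}g_j=0\quad(1\le j\le n-\kappa),\qquad \operatorname{Im}(e^{-i\theta}p)=0,\\
\prod_{\nu=0}^{d-1}\big(\operatorname{Re}x_1-w_1-b-\nu\ell/d\big)=0 .
\end{gather*}
Apply Theorem~\ref{thm:B} with $m=2$, to constant multiples of $\xi$ and $i\xi$ on the $t$-square. There are at most $Cd^2\cdot d^{2\kappa-2}=Cd^{2\kappa}$ regular solutions.

The last equation cuts out $d$ vertical segments of $Q$. Write $v=\operatorname{Im}w$, and consider a point of these segments where $f\ne0$, $\arg f\equiv\theta\pmod\pi$ and $\partial_v\arg f\ne0$. The last two equations have independent differentials on the tangent plane of the trajectory, and the $dg_j$ vanish on this plane. So the point is a regular solution.

Integrating over $\theta$, we find that the total variation of $\arg f$ along the $d$ segments, away from the zeroes of $f$, is at most $Cd^{2\kappa}$. Integrating over $b$ gives $\int_Q|\partial_v\arg f|\,dA\le Cd^{2\kappa-1}$. Horizontal segments are treated in the same way. Since $|\nabla\arg f|=|f'/f|$, and finitely many of the squares cover a fixed annulus around the circle, we obtain
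\[
\int_{\text{annulus}}|f'/f|\,dA\le Cd^{2\kappa-1}.
\]

Hence there is a circle $|z|=R$, with $1+c\le R\le C$ and containing no zero of $f$, on which
\[
\oint|f'/f|\,|dz|\le M:=Cd^{2\kappa-1}.
\]
By the argument principle, $f$ has at most $M$ zeroes $z_i$ in $D_R$. Also $\log|f|$ oscillates by at most $M$ on this circle. Write
\[
f=f_0\prod_i\frac{R(z-z_i)}{R^2-\bar z_iz}.
\]
The function $\log|f_0|$ is harmonic on $D_R$ and lies between $\log\max_{\overline{D_R}}|f|-M$ and $\log\max_{\overline{D_R}}|f|$. The logarithm of the modulus of each Blaschke factor has mean at least $-1-\log R$ on $|z|=1/e$. This bounds the ratio of maxima. Finally, on $D_1$ we have $|f'/f|\le CM+\sum_i|z-z_i|^{-1}$, which bounds the integral.\qed

\section{The order estimate under the D-property}\label{sec:order}

\subsection{Outline of the induction}
Assume the hypotheses of Theorem~\ref{thm:BS}, and fix $\lambda\ge1$. Put $\omega(z)=(1,\gamma(z))$ and
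\[
\m(I):=\int_{D_1}\log^+\frac1{|I(\omega(z))|}\,dA .
\]

\begin{Prop}\label{prop:ideal}
Every homogeneous unmixed ideal $I\subset K[x_0,\dots,x_n]$ with $1\le\codim I\le n$ satisfies
\[
\m(I)\le C\lambda\,\tl(I)^{n/\codim I}.
\]
\end{Prop}

To deduce Theorem~\ref{thm:C}, take $I=(p)$ and $\lambda=1+\h(p)/d$, so that $\tl(p)\le2d$. By (E2) there is $z\in D_1$ with $-\log\|p\|_{\omega(z)}\le C\lambda d^n$. Since $|\omega(z)|\ge1$, this gives $\ord_\gamma p\le Cd^{n-1}(d+\h(p))$.

We prove the proposition by induction on the dimension. By (E1) and the superadditivity of $x\mapsto x^{n/\codim I}$, it suffices in each dimension to treat primes.

\subsection{Polynomials of small weighted size}
For $\lambda=1$ the next two lemmas are in \cite{BS}. The first proof is the familiar combination of small points with Siegel's lemma, as used by Amoroso and David \cite{AD}. The second adapts Nesterenko's argument \cite{N}.

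\begin{Lem}\label{lem:small}
A prime $\fq\subset R$ of codimension $r\ge1$ contains a polynomial $F\ne0$ with $\tl(F)\le C\tl(\fq)^{1/r}$.
\end{Lem}

\begin{proof}
Let $N=\binom{L+n}{n}$, and let $H$ be the codimension of $W=\{F\in\fq:\deg F\le L\}$ in the space of polynomials of degree at most $L$. Chardin's bound \cite{Ch} is $H\le\deg\fq\cdot\binom{L+n-r}{n-r}$, so $H/N\le C\deg\fq/L^r$. Take $L=\lceil C_1\tl(\fq)^{1/r}\rceil$, with $C_1$ so large that $H\le N/2$.

By Zhang's inequality for the essential minimum \cite{Z}, the algebraic points of height at most $e:=C(1+\h(\fq)/\deg\fq)$ are Zariski dense in the variety of $\fq$. Thus $W\otimes\overline{\mathbb Q}$ is cut out by evaluation at $H$ such points, and the height of the subspace $W$ is at most $CHLe$. By the Bombieri--Vaaler lemma \cite{BV}, $W$ contains $F\ne0$ with
\[
\h(F)\le\frac{CHLe}{N-H}+C\le CL\,\frac{\deg\fq+\h(\fq)}{L^r}+C\le C\lambda L.\qedhere
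\]
\end{proof}

\begin{Lem}\label{lem:transverse}
Let $\fp\subset R$ be a nonzero prime containing no nonzero $\xi$-invariant ideal. There is $F\in\fp$ such that $\xi F\notin\fp$ and both $\tl(F)$ and $\tl(\xi F)$ are at most $C\tl(\fp)^{1/\codim\fp}$.
\end{Lem}

\begin{proof}
Choose $F_0\in\fp\setminus0$ with $t:=\tl(F_0)\ge1$ minimal. For bounded $i$ we have $\tl(\xi^iF_0)\le Ct$. By Lemma~\ref{lem:small}, it is enough to show that $\xi^iF_0\notin\fp$ for some bounded $i$.

Put $I_i=(F_0,\dots,\xi^iF_0)$. Define $i_0=0$ and $i_{\nu+1}=i_\nu+e_\nu$, where $e_\nu$ depends only on $i_\nu,\xi,K$ and is chosen below. Suppose that $I_{i_n}\subset\fp$. The codimensions of $I_{i_0},\dots,I_{i_n}$ in $R_\fp$ are nondecreasing and lie between $1$ and $n$. So for some $\nu$, the ideals $I_{i_\nu}$ and $I_{i_{\nu+1}}$ have the same codimension $r$ there. A prime $\fq\subset\fp$ of codimension $r$ containing $I_{i_{\nu+1}}$ is then minimal over $I_{i_\nu}$.

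Choose successively integer combinations $F_1,\dots,F_r$ of $F_0,\dots,\xi^{i_\nu}F_0$ that form a system of parameters in $R_\fq$. At each step we must avoid at most $(C_\nu t)^n$ primes, none of which contains $I_{i_\nu}$. Coefficients of size $(C_\nu t)^n$ therefore suffice, and $\tl(F_j)\le C_\nu t$. Here $C_\nu$ denotes constants that depend also on $i_\nu$.

Let $\ell$ be the colength of $(F_1,\dots,F_r)$ in $R_\fq$. By (E7), $\ell\,\tl(\fq)\le C_\nu t^r$. By Lemma~\ref{lem:small} and the minimality of $t$, we have $t^r\le C\tl(\fq)$. So $\ell$ is at most an integer depending only on $i_\nu,\xi,K$, which we take as $e_\nu$.

The prime $\fq$ is not invariant, so there is $g\in\fq$ with $\xi g\notin\fq$. For some $b\notin\fq$ we have $bg^\ell\in I_{i_\nu}$, and hence $\xi^\ell(bg^\ell)\in I_{i_\nu+\ell}\subset\fq$. But $\xi^\ell(bg^\ell)\equiv\ell!\,b\,(\xi g)^\ell\not\equiv0\pmod\fq$, a contradiction.
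\end{proof}

\subsection{Base cases}
Suppose first that $\dim\fp=0$. For $|b|=1$ we have $\|\omega(z)-b\|\ge c\max_j|b_0\gamma_j(z)-b_j|$. These functions lie in a fixed finite-dimensional space of holomorphic functions. Since $\gamma$ is dense, one of them has norm at least $c$. By compactness, $\int_{D_1}\log^+(1/\|\omega(z)-b\|)\,dA\le C$ uniformly in $b$. So (E6) gives $\m(\fp)\le C\deg\fp$.

Suppose next that $x_0\in\fp$, or that $\fp$ contains a nonzero invariant ideal. Let $Q$ be the polynomial given by the global D-property. The minimal primes over an invariant ideal are invariant, so $x_0Q$ vanishes on the variety of $\fp$. By (E5), $\rho_\fp(\omega(z))\ge c|Q(\gamma(z))|$. Since $Q\circ\gamma\not\equiv0$, (E4) gives $\m(\fp)\le C\lambda\tl(\fp)$.

\subsection{The induction step}
Let $\fp$ be any other prime, of codimension $r\le n-1$, and put $t=\tl(\fp)^{1/r}$. Take $F$ from Lemma~\ref{lem:transverse}, and let $G=\xi F$ and $f=F\circ\gamma\not\equiv0$. Then $G\circ\gamma=af'$.

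Compare $|G|_v$ with $|F|_v$ at all absolute values other than the usual one. This gives
\[
0\le\h(G)\le\log|G|-\log|F|+\h(F)+C\log(2\deg F),
\]
so $|F|/|G|\le e^{C\lambda t}$. Write $\rho=\rho_\fp(\omega(z))$. By (E5) and Gelfond's inequality,
\[
\|G^2\|_{\omega(z)}\le e^{E(z)}\rho^2,\qquad E(z):=C\lambda t+2\log^+|af'/f| .
\]
Theorem~\ref{thm:A} and the concavity of the logarithm give $\int_{D_1}E\,dA\le C\lambda t$.

Let $J$ be the ideal given by (E3) for $\fp$ and $x_0G^2$. The factor $x_0$ only makes the form nonconstant, and does not increase $\|\cdot\|_\omega$. If $\rho\le e^{-E(z)}$, the estimate in (E3) applies at $\omega(z)$. Otherwise we use (E4). In both cases
\[
\log^+\frac1{|\fp(\omega(z))|}\le\log^+\frac1{|J(\omega(z))|}+C\lambda\,\tl(\fp)\,t+C\deg\fp\cdot E(z).
\]
Integrating, we get $\m(\fp)\le\m(J)+C\lambda\,\tl(\fp)^{(r+1)/r}$. Now $\codim J=r+1\le n$ and $\tl(J)\le C\tl(\fp)^{(r+1)/r}$. The induction hypothesis gives $\m(\fp)\le C\lambda\,\tl(\fp)^{n/r}$. This proves Proposition~\ref{prop:ideal}, and with it Theorem~\ref{thm:C}.\qed

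\section{The order estimate without heights}\label{sec:noheight}

We prove Theorem~\ref{thm:D}. Determinants of Taylor coefficients were used for this purpose in \cite{B1,CY2}. The sharp rate comes from applying them to all multiples of $p$ at once.

We may assume that the coefficients of $\xi$ are algebraic integers. We may also assume that $d$ is large, since bounded degrees are handled by compactness. Let $N=\binom{2d+n}{n}$ and $M=\lceil C_2d^n\rceil\ge N$, with $C_2$ a large constant. For integers $0\le j_1<\dots<j_N\le M$ consider
\[
W(x)=\det\big(\xi^{j_i}x^\alpha\big)_{1\le i\le N,\ |\alpha|\le2d}.
\]
This polynomial has degree at most $Cd^{2n}$. Its coefficients are algebraic integers, all of whose conjugates are at most $N!\,(CM)^{NM}\le\exp(Cd^{2n}\log d)$.

\subsection{A lower bound for the determinant}
Let $x^0\in\gamma(D_1)$ be the point in the statement. We claim that, for a suitable choice of the $j_i$,
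\begin{equation}\label{eq:lower}
\log|W(x^0)|\ge-Cd^{2n}\log d .
\end{equation}

Suppose that $x^0$ is algebraic and nonsingular. By Nesterenko's multiplicity estimate \cite{N}, a nonzero polynomial of degree at most $2d$ vanishes to order at most $M$ at $x^0$ along the dense trajectory. So the $j_i$ can be chosen with $W(x^0)\ne0$, and \eqref{eq:lower} is Liouville's inequality.

For the other case take $j_i=i-1$. Then $W=W_d$ is a Wronskian, and it is nonzero when $\xi$ has a dense trajectory. Liouville's inequality for its coefficients gives $\log|W_d|\ge-Cd^{2n}\log d$. Let $\mathbb B$ be a ball containing the unit polydisc. By the Remez inequality of Brudnyi and Ganzburg \cite{BG},
\[
\operatorname{vol}\{x\in\mathbb B:|W_d(x)|<d^{-2\deg W_d}\,|W_d|\}\le C_{\mathbb B}\,d^{-2}.
\]
By the Borel--Cantelli lemma, almost every $x^0$ satisfies \eqref{eq:lower} for all large $d$. Let $\mathcal N$ consist of the remaining points and the zeroes of $\xi$.

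\subsection{An upper bound for the determinant}
Normalize $|p|=1$ and put $S=\ord_\gamma p$. The solution of $\dot x=\xi(x)$ starting at $x^0$ stays in $\gamma(D_1)$ for complex times $|t|\le c$. By Cauchy's estimate, every polynomial $F$ satisfies
\[
|\xi^jF(x^0)|\le j!\,c^{-j}\max_{\overline{D_1}}|F\circ\gamma| .
\]

Give the polynomials of degree at most $2d$ the Hermitian product in which the monomials are orthonormal. Choose an orthonormal basis whose first $N'=\binom{d+n}{n}$ elements have the form $pq$ with $\deg q\le d$. This change of basis does not affect $|W(x^0)|$. By Gelfond's inequality $|q|\le e^{Cd}$, so these $N'$ elements are at most $e^{Cd-S}$ on $\gamma(\overline{D_1})$. The others are at most $e^{Cd}$. Expanding the determinant gives
\[
\log|W(x^0)|\le-N'S+Cd^{2n}\log d .
\]
Since $N'\ge d^n/n!$, comparison with \eqref{eq:lower} yields $S\le Cd^n\log d$.\qed

\section{Appendix: some examples}\label{sec:examples}

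\subsection{The exponents in Theorem~\ref{thm:B}}
On a dense real trajectory in $\R^n$, the polynomials of degree at most $\delta$ span a space of dimension $\binom{\delta+n}{n}$. By interpolation and a small perturbation, one of them has at least $\binom{\delta+n}{n}-1$ simple zeroes. Taking products of $m$ such trajectories shows that the exponent $n$ cannot be lowered. The equations $\sin(\Lambda t_i)=0$ show the same for the exponent of $\Lambda$.

\subsection{The rate in Theorem~\ref{thm:D}}
Let $n\ge2$ and $\gamma=(z,e^{\alpha_2z},\dots,e^{\alpha_nz})$, where the $\alpha_j$ are algebraic and linearly independent over $\mathbb Q$. Choose $p$ of degree at most $d$, with $|p|=1$, such that $p\circ\gamma$ vanishes at $0$ to order at least $d^n/n!$. The Schwarz lemma on the disc of radius $d^{n-1}$ gives
\[
\ord_\gamma p\ge\frac{n-1}{n!}\,d^n\log d-Cd^n .
\]

\subsection{No unconditional order bound exists}
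Let $\gamma=(e^z,e^{\alpha z})$ with $\alpha\in(0,1)$ irrational, and let $p=x_1^k-x_2^d$ with $1\le k\le d$. Then $\ord_\gamma p\ge-\log|k-d\alpha|-Cd$. For a suitable Liouville number $\alpha$, this exceeds any prescribed function of $d$ infinitely often. So Theorem~\ref{thm:A} cannot be obtained by way of a bound for the order.

\end{document}
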